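\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cnx}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}

\newcommand{\xR}{\mathbf{R}}
\newcommand{\xT}{\mathbf{T}}
\newcommand{\xZ}{\mathbf{Z}}
\newcommand{\xX}{\mathbf{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
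\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\mean}{\operatorname{mean}}

\numberwithin{equation}{section}

\begin{document}

\title{Global bifurcation of three-dimensional\\ pure gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global continua of smooth, doubly periodic, three-dimensional travelling water waves driven by gravity alone. Without surface tension this is a small divisor problem, and the existing theory is confined to a neighborhood of the flat surface. We prove that almost every linear diamond wave in finite depth is the origin of a connected set of exact waves. Along this set, either a fixed $C^m$ norm of the surface blows up, or the flow approaches horizontal stagnation, or the depth degenerates, or a two-dimensional wave is reached. In deep water we obtain a similar result for a dense set of angles. The proof freezes two spectral invariants of the linearized operator. On their level sets the equations are equivalent, at any amplitude, to a compact perturbation of the identity, so that degree theory applies.
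\end{abstract}

\tableofcontents
\vspace{5mm}

\section{Introduction}

In two space dimensions, periodic travelling gravity waves can be followed from the flat surface up to the wave of greatest height. We ask whether a global theory also exists in three dimensions. The natural place to look is the class of diamond, or short-crested, waves, which are produced by two oblique wave trains of equal amplitude.

Take the speed of the wave to be $1$ and its period in the direction of propagation $Ox_1$ to be $2\pi$. The elevation $\sigma$ of the surface and the trace $\psi$ of the velocity potential then satisfy
\begin{equation}\label{syst}
\left\{
\begin{aligned}
&\mu\sigma+\partial_{x_1}\psi+\frac12|\nabla\psi|^2
-\frac12\frac{\bigl(G(\sigma)\psi+\nabla\sigma\cdot\nabla\psi\bigr)^2}{1+|\nabla\sigma|^2}=0,\\
&G(\sigma)\psi-\partial_{x_1}\sigma=0 .
\end{aligned}
\right.
\end{equation}
Here $\mu>0$ measures gravity and $G(\sigma)$ is the Dirichlet to Neumann operator of the domain $\{-h<z<\sigma(x)\}$, with $0<h\le\infty$. The period in $x_2$ is denoted by $2\pi\ell$.

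For solutions independent of $x_2$, the global theory is due to Krasovskii~\cite{Kr} and to Keady and Norbury~\cite{KN}. It led to the proof of the Stokes conjecture by Amick, Fraenkel and Toland~\cite{AFT} and by Plotnikov~\cite{Pl82}. It rests on the fact that the equations can be written as a compact perturbation of the identity, which is the setting of Rabinowitz's theorem~\cite{Ra}. In three dimensions, the survey~\cite[\S8]{Survey} records that no large amplitude theory was available. The first global result was obtained recently by Hilder, To and Wahl\'en~\cite{HTW}, for waves \emph{with surface tension}, irrotational or on Beltrami flows. Surface tension makes the problem elliptic, and is essential there, as it is in the local theory of Reeder and Shinbrot~\cite{RS} and of Craig and Nicholls~\cite{CN}.

For pure gravity waves, the dispersion relation
\begin{equation}\label{disp}
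\mu|\xi|\tanh(h|\xi|)=\xi_1^2
\end{equation}
defines an unbounded curve. Inverting the linearized equations loses derivatives and, in general, produces small divisors. Plotnikov~\cite{Pl79,Pl80} found small waves in finite depth by fixing a rational value of $\mu/\ell$, which keeps the divisors away from zero. Iooss and Plotnikov~\cite{IP,IP2} solved the small divisor problem in deep water by a Nash--Moser scheme. They obtained small waves for amplitudes in a set of asymptotically full measure (see~\cite{FMT} for time quasi-periodic waves). Alazard and M\'etivier~\cite{AM} then proved that sufficiently regular diamond waves of \emph{any} size are $C^\infty$ under a diophantine condition, and suggested that their paradifferential method could also be used for existence. To our knowledge, all existence results for doubly periodic three-dimensional solutions of \eqref{syst} have remained local.

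Our main result, Theorem~\ref{theo:main}, is a global bifurcation theorem for \eqref{syst}. For every $\ell$ and almost every finite $h$, a connected set of smooth three-dimensional waves bifurcates from the flat surface. It contains waves which are arbitrarily large in a fixed $C^m$ norm, or arbitrarily close to horizontal stagnation, unless the depth degenerates or the set reaches another two-dimensional solution. In particular it cannot be a closed loop of three-dimensional waves. Outside of shallow water, it cannot end by returning to a flat surface either. Nothing is assumed about the dimension of the kernel at the bifurcation point, or about the coefficients of the Stokes expansion. Theorem~\ref{theo:deep} is the counterpart in deep water.

The proof rests on two observations. The first is a count of parameters. At a wave of any amplitude, the divisors of the linearized operator are, up to $O(k_1^{-2})$,
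\begin{equation}\label{divisors}
|k_2|-\nu k_1^2-\kappa,\qquad k\in\xZ^2,
\end{equation}
where $\nu$ and $\kappa$ are two numbers attached to the wave~\cite{IP,AM}. Along a branch with fixed $\ell$ and $h$ these numbers move, and one expects to meet a dense set of resonances. But \eqref{syst} has three parameters $\mu,\ell,h$. This is just enough to hold both $\nu$ and $\kappa$ fixed and still have a branch. Adjusting parameters in order to fix the frequencies is a classical device of perturbation theory~\cite{Moser}; here it is used far from any perturbative regime.

The second observation is that, once $\nu$ and $\kappa$ are fixed, the loss of derivatives can be removed at any amplitude. We construct an \emph{injective} parametrix for the linearized system, and we discard its interactions from low to high frequencies. When the resulting operator is applied to \eqref{syst}, it gives an equivalent equation of the form identity plus compact (Theorem~\ref{theo:fixed}). The idea of replacing the Nash--Moser scheme by a paradifferential inverse is due to H\"ormander~\cite{HoNash}. Delort~\cite{Delort} and Alazard and Shao~\cite{AS,AS2} have developed paradifferential methods for perturbative small divisor problems. What we add is a formulation valid on arbitrary bounded sets, as degree theory requires.

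\section{Main results}

\subsection{The equations}

Write $x=(x_1,x_2)$ for the horizontal variables, $z$ for the vertical one and $\nabla$ for the horizontal gradient. Given periodic functions $\sigma>-h$ and $\psi$, let $\phi$ be the periodic harmonic function in $\{-h<z<\sigma(x)\}$ which equals $\psi$ on the surface and satisfies $\partial_z\phi=0$ on $z=-h$. If $h=\infty$, the last condition is replaced by $\nabla_{x,z}\phi\to0$ as $z\to-\infty$. Then
$$
G(\sigma)\psi=(\partial_z\phi-\nabla\sigma\cdot\nabla\phi)\big|_{z=\sigma}.
$$
In the frame of the wave, the velocity potential is $\Phi=x_1+\phi$. The vertical and horizontal components of the velocity at the surface, and the Taylor coefficient, are
\begin{equation}\label{coefs}
\fb=\frac{G(\sigma)\psi+\nabla\sigma\cdot\nabla\psi}{1+|\nabla\sigma|^2},\qquad
V=(1,0)+\nabla\psi-\fb\nabla\sigma,\qquad
\fa=\mu+V\cdot\nabla\fb .
\end{equation}
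System \eqref{syst} says that $\partial_n\Phi=0$ and $|\nabla_{x,z}\Phi|^2+2\mu\sigma=1$ on the surface. The choice of the Bernoulli constant fixes the origin of $z$.

\begin{defi}\label{defi:wave}
A \emph{diamond wave} is a tuple $w=(\sigma,\psi,\mu,\ell,h)$, with $\mu,\ell>0$ and $0<h\le\infty$, where $(\sigma,\psi)$ is a $C^\infty$ solution of \eqref{syst} such that:
\begin{enumerate}[i)]
\item $\sigma$ and $\psi$ are invariant under the translations by $(\pi,\pm\pi\ell)$;
\item $\sigma$ is even in $x_1$ and $\psi$ is odd in $x_1$;
\item $h+\sigma>0$ and $V_1>0$ everywhere.
\end{enumerate}
It is \emph{flat} if $\sigma=\psi=0$, \emph{two-dimensional} if it does not depend on $x_2$, and \emph{three-dimensional} otherwise.
\end{defi}

\begin{rema}
A three-dimensional wave is not constant in any direction. Indeed, ii) rules out oblique plane waves, and a solution depending on $x_2$ alone is flat. Unlike~\cite{IP,AM}, we do not require evenness in $x_2$, because the translations in $x_2$ will be used in the proof.
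\end{rema}

Since $\ell$ will vary, we rescale $x_2$ once and for all. From now on, functions are defined on $\xT^2=(\xR/2\pi\xZ)^2$, and
$$
\nabla=(\partial_1,\ell^{-1}\partial_2),\qquad \cnx=\nabla\cdot{} ,\qquad
|g|_m=\sum_{i\le m}\sup|\nabla^i g| .
$$
Thus $|\cdot|_m$ is the $C^m$ norm in the physical variables. The norm of $H^s(\xT^2)$ is denoted by $\|\cdot\|_s$. Sets of waves carry the topology of $C^\infty(\xT^2)$ for $(\sigma,\psi)$ and the usual one for the parameters.

\subsection{Global continua of diamond waves}

In Section~\ref{sec:lin} we attach to every diamond wave two real numbers $\nu(w)>0$ and $\kappa(w)$, by the explicit formulas \eqref{definu} and \eqref{kappa}. These are the constants in \eqref{divisors}. For a flat wave,
\begin{equation}\label{flatinv}
\nu=\frac{\ell}{\mu},\qquad \kappa=-\frac{\ell\mu}{2},
\end{equation}
as one can guess by solving \eqref{disp} for $k_2$ when $\xi=(k_1,k_2/\ell)$ is large.

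Fix $\ell_0>0$ and $0<h_0\le\infty$, and define $\mu_0$ by requiring that $\xi=(1,1/\ell_0)$ solves \eqref{disp}. Let $w_0=(0,0,\mu_0,\ell_0,h_0)$ and let $\nu_0,\kappa_0$ be its invariants. The equations linearized at $w_0$ have a solution with $\sigma=\cos x_1\cos x_2$. In finite depth we assume that
\begin{equation}\label{dioph}
\dist\bigl(\nu_0k_1^2+\kappa_0,\xZ\bigr)\ge k_1^{-3/2}
\quad\text{for all large enough integers }k_1 .
\end{equation}
For each $\ell_0$, this holds for almost every $h_0$. Indeed, $h_0\mapsto\nu_0$ is a diffeomorphism onto an interval and $\kappa_0=-\ell_0^2/(2\nu_0)$. In a compact interval of values of $\nu_0$, the inequality of index $k_1$ fails on a set of measure $O(k_1^{-3/2})$, and the Borel--Cantelli lemma applies. Condition \eqref{dioph} also holds if $q\nu_0\in\xZ$ and $q\kappa_0\notin\xZ$ for some integer $q$.

\begin{theo}\label{theo:main}
There is an absolute integer $m$ with the following property. Let $h_0<\infty$ and assume \eqref{dioph}. Let $\cW$ be the set of diamond waves of finite depth such that $\nu(w)=\nu_0$ and $\kappa(w)=\kappa_0$, and let $\cS$ be the closure in $\cW$ of the set of its three-dimensional elements. Then $w_0\in\cS$, and the connected component $\cC$ of $w_0$ in $\cS$ has at least one of the following properties:
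\begin{enumerate}[\rm(a)]
\item $\sup_{\cC}|\sigma|_m=\infty$;
\item $\inf_{\cC}\min_{x}V_1=0$;
\item $\inf_{\cC}\min_x(h+\sigma)=0$ or $\sup_{\cC}h=\infty$;
\item $\cC$ contains a two-dimensional wave other than $w_0$.
\end{enumerate}
If $\mu_0\le2$, then {\rm(d)} can be replaced by
\begin{enumerate}
\item[\rm(d$'$)] $\cC$ contains a two-dimensional wave which is not flat.
\end{enumerate}
\end{theo}

The inequality $\mu_0\le2$ holds for every $\ell_0$ as soon as $\tanh h_0\ge1/2$, hence whenever the depth exceeds $9\%$ of the wavelength.

In deep water one parameter is missing, and only $\nu$ can be fixed. We take it rational, as in~\cite{Pl80}, and let $\kappa$ move in an interval where the numbers \eqref{divisors} do not vanish. If $h_0=\infty$, then $\nu_0=\sqrt{1+\ell_0^2}=1/\sin\theta$, where $2\theta$ is the angle between the two wave trains. Suppose that $\nu_0=q'/q$ in lowest terms. Since $q'>q$, the number $q\kappa_0=(q^2-q'^2)/(2q')$ is not an integer. So $\kappa_0$ lies in a component $I\subset(-\infty,0)$ of $\xR\setminus q^{-1}\xZ$.

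\begin{theo}\label{theo:deep}
Let $h_0=\infty$ and assume that $\sin\theta$ is rational. Let $\cW$ be the set of diamond waves of infinite depth such that $\nu(w)=\nu_0$ and $\kappa(w)\in I$, and define $\cS$ as above. Then $w_0\in\cS$, and its connected component $\cC$ in $\cS$ satisfies {\rm(a)}, {\rm(b)}, {\rm(d$'$)} or
\begin{enumerate}
\item[\rm(c$'$)] $\kappa(\cC)$ accumulates at an endpoint of $I$.
\end{enumerate}
\end{theo}

For the regular hexagonal pattern, for instance, $\theta=\pi/6$, $\nu_0=2$, $\kappa_0=-3/4$ and $I=(-1,0)$.

\begin{rema}
i) In dimensional terms, one can keep gravity and depth fixed in Theorem~\ref{theo:main}. The speed and the two periods then vary along $\cC$.

ii) The parameters $\mu$ and $\ell$ do not appear in the alternatives. We prove in Section~\ref{sec:param} that they cannot degenerate on their own.

iii) The theorems do not say which alternative occurs, and (c), (c$'$) or (d) alone would not imply that the waves become steep. We do not compute $m$. Whether it can be lowered to $1$ or $2$, and whether some of the sets $\cC$ lead to a three-dimensional wave of greatest height, are left open.
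\end{rema}

\subsection{Reduction to a fixed point equation}\label{sec:states}

We prove both theorems at once, with a bifurcation parameter $\tau\in I$. In finite depth we put $I=(0,\infty)$, $h=\tau$ and $\kappa_*=\kappa_0$. In deep water $I$ is the interval above, $h=\infty$ and $\kappa_*=\tau$.

Let $X^s$ be the space of real pairs $u=(\sigma,\psi)\in H^s(\xT^2)^2$ which are invariant under the translation by $(\pi,\pi)$, with $\sigma$ even and $\psi$ odd in $x_1$. For $w=(u,\mu,\ell,\tau)$, denote by $F(w)=(F_1,F_2)$ the left-hand side of \eqref{syst}. It has the same symmetries as $u$.

\begin{defi}
For $r\ge5$, the set $\cU^r$ of \emph{states} consists of the $w=(u,\mu,\ell,\tau)$ in $X^r\times(0,\infty)^2\times I$ for which $h+\sigma$, $V_1$ and $\fa$ are positive. A subset of $\cU^r$ is \emph{$r$-bounded} if, on this subset, $\|u\|_r$ is bounded, $(\mu,\ell,\tau)$ stays in a compact part of $(0,\infty)^2\times I$, and $h+\sigma$, $V_1$, $\fa$ have a positive lower bound.
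\end{defi}

A state need not be a solution. The functions $\nu$ and $\kappa$ will be defined on $\cU^r$ for large $r$, and we call $w$ \emph{tuned} if
$$
\nu(w)=\nu_0,\qquad \kappa(w)=\kappa_* .
$$
By Lemma~\ref{lemm:taylor} below, $\cW$ is identified with the set of smooth tuned states such that $F(w)=0$.

\begin{theo}\label{theo:fixed}
There is an absolute integer $s_0$ such that, for every $s_0$-bounded set $\cB$, there is a continuous map $\cK\colon\cB\to X^{s_0}$ with the following properties.
\begin{enumerate}[i)]
\item A tuned state $w\in\cB$ solves \eqref{syst} if and only if $u+\cK(w)=0$.
\item For all real $s\ge s_0$ and all $w\in\cB$ with $u\in X^s$,
\begin{equation}\label{gain}
\|\cK(w)\|_{s+1/8}\le C\|u\|_s ,
\end{equation}
where $C$ depends only on $\cB$, on $s$ and on an upper bound for $\|u\|_s$.
\end{enumerate}
\end{theo}

Iterating \eqref{gain} bounds every Sobolev norm of a tuned solution in $\cB$. This gives the following version of the regularity theorem of~\cite{AM}, with uniform bounds.

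\begin{coro}\label{coro:compact}
Tuned solutions in $\cU^{s_0}$ are smooth. The topologies of $H^{s_0}$ and of $C^\infty$ agree on $\cW$, and closed $s_0$-bounded subsets of $\cW$ are compact.
\end{coro}

Theorem~\ref{theo:fixed} is proved in Sections~\ref{sec:lin}--\ref{sec:para}. Theorems~\ref{theo:main} and~\ref{theo:deep} are deduced from it in Sections~\ref{sec:param} and~\ref{sec:degree}, with $m=s_0+1$.

\section{Linearization}\label{sec:lin}

\begin{nota}
A function attached to a state is \emph{controlled} if, for every integer $\rho$, there is $r$ such that its $C^\rho$ norm is bounded on each $r$-bounded set. For a function on $\xT^2\times\xZ^2$, we write $c(y,k)=O(a_k)$ when the functions $c(\cdot,k)/a_k$ are controlled uniformly in $k$. In all our constructions $r$ depends on $\rho$ alone. This is why $s_0$ will be an absolute constant.
\end{nota}

\subsection{The linearized equations}

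We use two standard facts (see \cite{CN,Lannes,LannesBook,IP}). For each integer $t\ge4$, the map $(\sigma,\psi,\ell,h)\mapsto G(\sigma)\psi$ is smooth from $H^t\times H^t$ and the parameters to $H^{t-1}$, on the open set where $h+\sigma>0$; in deep water $h=\infty$ is fixed. Its derivative with respect to $\sigma$ is
$$
\dot\sigma\mapsto-G(\sigma)(\fb\dot\sigma)-\cnx\bigl((\nabla\psi-\fb\nabla\sigma)\dot\sigma\bigr).
$$
By compactness, the derivatives of this map are bounded on $(t+1)$-bounded sets. In particular $\fb$, $V$ and $\fa$ are controlled.

Let $F'=F'(w)$ be the derivative of $F$ with respect to $u$, and let $(f_1,f_2)=F'(\dot\sigma,\dot\psi)$. As in \cite{Lannes,AM}, we use Alinhac's good unknown $\dot v=\dot\psi-\fb\dot\sigma$. Differentiating \eqref{syst} gives, at any state,
\begin{equation}\label{lin1}
f_2=G(\sigma)\dot v-\cnx(V\dot\sigma),\qquad
f_1+\fb f_2=\fa\dot\sigma+V\cdot\nabla\dot v .
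\end{equation}
Eliminating $\dot\sigma$, we obtain
\begin{equation}\label{lin2}
L\dot v=f_2+\cnx\bigl(\fa^{-1}(f_1+\fb f_2)V\bigr),\qquad
Lv:=G(\sigma)v+\cnx\bigl(\fa^{-1}(V\cdot\nabla v)V\bigr).
\end{equation}
The operator $L$ is real and symmetric.

\subsection{The Taylor sign condition}

The positivity of $\fa$ for solutions comes from the maximum principle argument of Wu~\cite{Wu}. We need a quantitative form of it.

\begin{lemm}\label{lemm:taylor}
Every diamond wave satisfies $\min\sigma\le0$ and $\fa\ge c\mu$, where $c>0$ depends only on an upper bound for $|\sigma|_2$ and a lower bound for $h+\sigma$.
\end{lemm}

\begin{proof}
We work in the physical variables. The function $|\nabla_{x,z}\Phi|^2$ is bounded, periodic and subharmonic, and its normal derivative vanishes on the bottom if there is one. It is therefore at most its maximum on the surface, which is $1-2\mu\min\sigma$. As $\partial_{x_1}\Phi$ has mean $1$ on any horizontal plane below the surface, we get $\min\sigma\le0$.

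The pressure $\mathcal P=\frac12-\mu z-\frac12|\nabla_{x,z}\Phi|^2$ is superharmonic and vanishes on the surface. By the above, $\mathcal P\ge\mu(\min\sigma-z)$. Put $\delta=\min\{1,h+\min\sigma\}$. Above the plane $z=\min\sigma-\delta$, the function $\mathcal P/(\mu\delta)$ dominates the harmonic function equal to $1$ on this plane and to $0$ on the surface. Harnack's inequality and Hopf's barrier then give $-\partial_z\mathcal P\ge c\mu$ on the surface. Finally, $\fb=V\cdot\nabla\sigma$ for a solution, so that on the surface $-\partial_z\mathcal P=\mu+\nabla_{x,z}\Phi\cdot\nabla_{x,z}\partial_z\phi=\fa$.
\end{proof}

\subsection{Change of variables}

For a real function $g$, let
$$
\lambda[g]=\sqrt{(1+|\nabla\sigma|^2)|\nabla g|^2-(\nabla\sigma\cdot\nabla g)^2}
$$
be the principal symbol of $G(\sigma)$ evaluated at $\nabla g$. The next lemma gives the change of variables of \cite{IP,AM}. We normalize it so that it respects translations.

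\begin{lemm}\label{lemm:change}
For each state in $\cU^r$, $r$ large, there are a unique $\nu>0$ and a unique diffeomorphism $x\mapsto y(x)$ of $\xT^2$ such that $y-x$ is periodic with zero mean, $y_1$ is odd in $x_1$, and
\begin{equation}\label{eikonal}
V\cdot\nabla y_2=0,\qquad V\cdot\nabla y_1=\sqrt{\nu\,\fa\,\lambda[y_2]} .
\end{equation}
This diffeomorphism and its inverse are controlled. They commute with the reflection in $x_1$ and with the translation by $(\pi,\pi)$. Translating $u$ in $x_2$ translates $y-x$ and leaves $\nu$ unchanged.
\end{lemm}

\begin{proof}
The streamlines $x_2=Z(x_1,t)$ are defined by
$$
\partial_{x_1}Z=\frac{V_2}{\ell V_1}(x_1,Z),\qquad Z(0,t)=t .
$$
The function $V_2/V_1$ is odd in $x_1$, so $Z$ is even in $x_1$. Hence $Z(-\pi,t)=Z(\pi,t)$, and $Z$ is $2\pi$-periodic in $x_1$ by uniqueness. Thus $(x_1,t)$ are coordinates on $\xT^2$. In these coordinates set
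\begin{equation}\label{Theta}
\Theta=\frac{\sqrt{\fa\,\lambda[t]}}{V_1},\qquad
\Gamma(t)=\frac1{2\pi}\int_0^{2\pi}\Theta(x_1,t)\,dx_1 .
\end{equation}
Both functions are positive, and $\Theta$ is even in $x_1$. The first equation in \eqref{eikonal} says that $y_2=\omega(t)$, and necessarily $\omega'>0$. The second one, with $y_1=0$ at $x_1=0$, says that $y_1=\sqrt{\nu\omega'}\int_0^{x_1}\Theta\,dx_1$. Then $y_1-x_1$ is periodic if and only if $\nu\omega'\Gamma^2=1$, and the periodicity of $\omega(t)-t$ determines $\nu$. So the only possibility is
\begin{equation}\label{definu}
\nu=\frac1{2\pi}\int_0^{2\pi}\frac{dt}{\Gamma(t)^2},\qquad
\omega'=\frac1{\nu\Gamma^2},\qquad
y_1=\frac1{\Gamma(t)}\int_0^{x_1}\Theta\,dx_1 ,
\end{equation}
the additive constant in $\omega$ being fixed by the mean. These formulas do define a controlled diffeomorphism, with $y_1$ odd and $y_2$ even in $x_1$. The statements on translations follow from uniqueness, since an odd $2\pi$-periodic function is also odd about $\pi$.
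\end{proof}

\subsection{The second invariant}

Consider the positive functions of $y$ given by
$$
\gamma=\lambda[y_2],\qquad J=\det(\partial x/\partial y),\qquad \varrho=\gamma J,
$$
and set $(Yv)(x)=(\varrho^{-1/2}v)(y(x))$. On functions of $y$, $\partial_j$ stands for $\partial/\partial y_j$.

\begin{lemm}\label{lemm:symbol}
One has $\cL:=Y^*LY=\nu\partial_1^2+P$, where, for $k\ne0$,
\begin{equation}\label{expP}
e^{-ik\cdot y}Pe^{ik\cdot y}=p_1(y,k)+p_0(y,k)+O(|k|^{-1}).
\end{equation}
The symbol $p_j(y,\xi)$ is homogeneous of degree $j$ in $\xi$ and controlled on $\{|\xi|=1\}$. Moreover
\begin{gather}
p_1=\sqrt{g_{11}\xi_1^2+2g_{12}\xi_1\xi_2+\xi_2^2},\qquad
g_{11}=\gamma^{-2}\lambda[y_1]^2>g_{12}^2,\label{p1}\\
p_0=\gamma^{-1}\lambda_{\rm sub}+\frac1{2i}\partial_y\cdot\partial_\xi p_1-\nu\varrho^{-1/2}\partial_1^2\varrho^{1/2},\label{p0}
\end{gather}
where $\lambda_{\rm sub}$ is real and bounded by a constant depending only on $|\sigma|_2$.
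\end{lemm}

\begin{proof}
By \eqref{eikonal},
$$
\int\fa^{-1}|V\cdot\nabla Yv|^2dx=\nu\int\varrho\,|\partial_1(\varrho^{-1/2}v)|^2dy
=\nu\int\Bigl(|\partial_1v|^2+\frac{\partial_1^2\varrho^{1/2}}{\varrho^{1/2}}|v|^2\Bigr)dy .
$$
Hence $P=Y^*G(\sigma)Y-\nu\varrho^{-1/2}\partial_1^2\varrho^{1/2}$, the last term being a multiplication operator.

For smooth $\sigma$, the operator $G(\sigma)$ is a classical pseudo-differential operator of order one. In the physical variables, the first two terms of its symbol depend only on $\nabla\sigma$, $\nabla^2\sigma$ and $\xi$ (see \cite[\S4]{AM}). Its subprincipal symbol is thus bounded in terms of $|\sigma|_2$, and it is real because $G(\sigma)$ is symmetric. Call $\lambda_{\rm sub}$ its expression in the new variables. Now $Y$ is the multiplication by $\gamma^{-1/2}$ followed by the change of variables for half-densities. The latter preserves the principal and subprincipal symbols \cite[\S18.1]{Ho3}. Multiplying on both sides by $\gamma^{-1/2}$ divides each of them by $\gamma$. This gives \eqref{p1} and \eqref{p0}.

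It remains to see that the $C^\rho$ norm of the remainder in \eqref{expP} involves a number of derivatives depending only on $\rho$. In the variables $y$ and $\zeta=z-\sigma$, the Laplace equation has controlled coefficients independent of $\zeta$. For any $M$, the usual boundary layer expansion gives an approximate solution
$$
e^{ik\cdot y+\zeta\Lambda(y,k)}\sum_{j=0}^M|k|^{-j}q_j\bigl(y,k/|k|,|k|\zeta\bigr)
$$
with boundary value $\varrho^{-1/2}e^{ik\cdot y}$. Here $\Lambda$ is the characteristic root with $\RE\Lambda\ge c|k|$. The $q_j$ are polynomials in their last argument with controlled coefficients, found by solving constant coefficient differential equations in that argument. After a cutoff near $\zeta=0$, the error in the equation has $H^t$ norm at most $C|k|^{t+1-M}$. By elliptic regularity, so does the error on the normal derivative at the boundary. Multiplication by $e^{-ik\cdot y}$ costs a factor $|k|^\rho$ in $C^\rho$, so it suffices to take $t=\rho+2$ and $M=2\rho+4$.
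\end{proof}

Define $b_0,\dots,b_4$ by the Taylor expansions, as $\eta\to0$,
\begin{equation}\label{defib}
p_1(y,\eta,1)=1+b_1\eta+b_2\eta^2+b_3\eta^3+\cdots,\qquad
p_0(y,\eta,1)=b_0+b_4\eta+\cdots .
\end{equation}
Since $P$ commutes with the reflection in $y_1$, the functions $b_0,b_2$ are even in $y_1$ and $b_1,b_3,b_4$ are odd. We set
\begin{equation}\label{defikappa}
b=b_0+\frac{b_2}\nu+\frac{b_1^2}{4\nu},\qquad \kappa=-\mean b,
\end{equation}
the mean being taken over $y\in\xT^2$. By \eqref{p1}, $b_1=g_{12}$ and $2b_2=g_{11}-g_{12}^2$. With \eqref{p0} and an integration by parts, this yields
\begin{equation}\label{kappa}
\kappa=\mean\Bigl(\frac\nu4(\partial_1\log\varrho)^2-\frac{\lambda_{\rm sub}(y,0,1)}\gamma-\frac{2g_{11}-g_{12}^2}{4\nu}\Bigr).
\end{equation}
In particular $\kappa$ is real.

The numbers $\nu$ and $\kappa$ are obtained from $w$ by solving one differential equation and by finitely many compositions, inversions, differentiations and integrations. Each of these operations is of class $C^1$ at the cost of a fixed number of derivatives. So $\nu$ and $\kappa$ are $C^1$ functions on $\cU^r$ for large $r$. They are invariant under translations in $x_2$. If $u=0$, then $y=x$, $\gamma=1/\ell$, $\Gamma^2=\mu/\ell$, $g_{11}=\ell^2$ and $g_{12}=\lambda_{\rm sub}=0$, which proves \eqref{flatinv}.

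\section{An injective parametrix}\label{sec:parametrix}

\subsection{A class of operators}

For $R\ge1$, let $S_R$ be the orthogonal projection on the frequencies $|k|\le R$. For $R<1$ put $S_R=0$. We need a class of operators which contains changes of variables and multipliers with small divisors. All we ask is that low frequencies be hardly transferred to much higher ones.

\begin{defi}\label{defi:order}
A family of operators $A=A(w)$ is \emph{of order $a$} if for every integer $\rho\ge0$ there is $r$ such that the Fourier matrix entries of $A$ are continuous on $\cU^r$ and, on each $r$-bounded set, there is $C$ with
\begin{align}
&\|A\|_{H^{t+a}\to H^t}\le C&&\text{for }|t|\le\rho,\label{ord1}\\
&\|(1-S_{CR})AS_R\|_{H^{-\rho}\to H^\rho}\le C&&\text{for }R\ge1 .\label{ord2}
\end{align}
\end{defi}

Given a function $c(y,k)$, we define $\Op(c)$ by $\Op(c)e^{ik\cdot y}=c(y,k)e^{ik\cdot y}$. For fixed $k$, all the symbols used below depend continuously on $w$.

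\begin{lemm}\label{lemm:calculus}
\begin{enumerate}[i)]
\item If $A$ is of order $a$, it is continuous in $w$ for the operator norm from $H^{t+a+1}$ to $H^t$, provided that $r$ is large enough in terms of $t$.
\item If $A$ and $B$ are of orders $a$ and $a'$, then $AB$ is of order $a+a'$.
\item If $c=O(\jk^a)$, then $\Op(c)$ and its adjoint are of order $a$.
\item $Y$, $Y^{-1}$ and their adjoints are of order $0$, and $F'$ is of order $1$.
\end{enumerate}
\end{lemm}

\begin{proof}
In the norm of i), $A-S_RAS_R$ is at most $C/R$, and $S_RAS_R$ is continuous in $w$. This proves i), and hence the continuity of the entries of a product. The rest of ii) follows by applying \eqref{ord1} and \eqref{ord2}, with a larger $\rho$, to
$$
(1-S_{C^2R})ABS_R=(1-S_{C^2R})AS_{CR}\,BS_R+(1-S_{C^2R})A\,(1-S_{CR})BS_R .
$$
In iii), the entry of index $(k',k)$ is bounded by $C\jk^a\langle k'-k\rangle^{-M}$, with $M$ as large as we wish if $r$ is large. Schur's test gives \eqref{ord1} and \eqref{ord2} for the operator and for its adjoint.

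A controlled change of variables satisfies \eqref{ord1}. Its entries are integrals of $e^{i(k\cdot y(x)-k'\cdot x)}$. They are $O(|k'|^{-M})$ for $|k'|\ge C\jk$ by non-stationary phase, which gives \eqref{ord2}. The four operators in iv) are products of such changes of variables with multiplications. Then $G(\sigma)$ is of order $1$ by Lemma~\ref{lemm:symbol}, and so is $F'$ by \eqref{lin1}.
\end{proof}

\subsection{Quasimodes}

We look for amplitudes $c(y,k)$ such that $c\,e^{ik\cdot y}$ is an approximate eigenfunction of $\cL$, with eigenvalue
$$
d(k)=|k_2|-\nu k_1^2-\kappa .
$$
This is a form of the descent method of \cite{IP,AM}. Introduce
\begin{gather*}
T_1=2i\nu\partial_1+b_1,\qquad
T_0=\nu\partial_1^2-ib_1\partial_1-i\partial_2+b_0+\frac{b_2}\nu,\\
T_{-1}=\frac{b_3}{\nu^2}+\frac{b_4}\nu-\frac{2ib_2}\nu\partial_1 .
\end{gather*}
The operator $T_0$ preserves parity in $y_1$, while $T_{\pm1}$ reverse it.

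\begin{lemm}\label{lemm:transport}
There are controlled periodic functions $\varphi,c_1,c_2$, with $\varphi,c_2$ even and $c_1$ odd in $y_1$, such that, with $c_0=e^\varphi$,
\begin{equation}\label{transport}
\begin{gathered}
T_1c_0=0,\qquad T_1c_1+(T_0+\kappa)c_0=0,\\
T_1c_2+(T_0+\kappa)c_1+T_{-1}c_0=0 .
\end{gathered}
\end{equation}
The construction commutes with translations, and $\varphi=c_1=c_2=0$ if $u=0$.
\end{lemm}

\begin{proof}
Write $\mean_1$ for the mean in $y_1$. Let $\varphi$ be the periodic function of zero mean such that
$$
\partial_1\varphi=\frac{ib_1}{2\nu},\qquad i\partial_2\mean_1\varphi=\mean_1 b+\kappa .
$$
The first equation is solvable because $b_1$ is odd in $y_1$, and the second one by \eqref{defikappa}. The function $\varphi$ is even in $y_1$, and
$$
T_1(e^\varphi g)=2i\nu e^\varphi\partial_1g,\qquad
e^{-\varphi}(T_0+\kappa)e^\varphi=\nu\partial_1^2\varphi-i\partial_2\varphi+b+\kappa .
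$$
The last expression is even and has zero mean in $y_1$. So the second equation in \eqref{transport} has a unique solution with $\mean_1(e^{-\varphi}c_1)=0$, and this solution is odd. Then $e^{-\varphi}((T_0+\kappa)c_1+T_{-1}c_0)$ is odd in $y_1$. Hence the third equation has a unique solution with $\mean_1(e^{-\varphi}c_2)=0$, and it is even. The last assertions follow from uniqueness.
\end{proof}

Choose a smooth function $\chi(\xi)$ with values in $[0,1]$, even in $\xi_1$, homogeneous of degree $0$ for $|\xi|\ge2$, supported in $\{\xi_2>0,\ |\xi|\ge1\}$ and equal to $1$ on $\{\xi_2\ge|\xi_1|,\ |\xi|\ge2\}$. Given $N\ge1$, set
$$
c^\flat(y,\xi)=\exp\bigl(\varphi(y)\chi(\xi/N)+\overline{\varphi(y)}\chi(-\xi/N)\bigr).
$$
For $k_2\ge0$, define
$$
c(y,k)=
\begin{cases}
c_0+c_1/k_1+c_2/k_1^2&\text{if }k_2\ge|k_1|\ge|k|^{1/4}\text{ and }|k|\ge2N,\\
c^\flat(y,k)&\text{otherwise},
\end{cases}
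$$
and extend this definition by $c(y,-k)=\overline{c(y,k)}$. Note that $c^\flat=c_0$ in the first case.

\begin{prop}\label{prop:quasi}
For each $N$,
\begin{equation}\label{quasi}
e^{-ik\cdot y}\cL\bigl(c\,e^{ik\cdot y}\bigr)=d(k)\,c+O\bigl(\jk^{-1}+|d(k)|\jk^{-1/4}\bigr).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $|k|$ is large and, since $\cL$ is real, that $k_2\ge0$. Expand $c(\cdot,k)$ in a Fourier series and apply \eqref{expP} and Taylor's formula. The left-hand side of \eqref{quasi} is found to be
\begin{equation}\label{action}
\nu(\partial_1+ik_1)^2c+(p_1+p_0)(y,k)\,c-i\partial_\xi p_1(y,k)\cdot\partial_yc+O(|k|^{-1}).
\end{equation}
We distinguish three regions, writing $d=d(k)$.

If $k_2<|k_1|$, then \eqref{action} equals $dc+O(|k|)$ and $|d|$ is comparable to $|k|^2$. So \eqref{quasi} holds.

Suppose that $k_2\ge|k_1|$ and $|d|\ge|k|^{1/4}$. By \eqref{defib}, the expression \eqref{action} equals $dc+k_1T_1c+O(1+k_1^2/|k|)$. We have $k_1T_1c=k_1T_1(c-c_0)=O(1)$ and $k_1^2\le C(|k|+|d|)$. The error is therefore $O(1+|d|/|k|)$, which is $O(|d||k|^{-1/4})$.

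Suppose finally that $k_2\ge|k_1|$ and $|d|<|k|^{1/4}$. Then $k_1^2$, $k_2$ and $|k|$ are comparable, so that $c=c_0+c_1/k_1+c_2/k_1^2$. Put $\delta=(1+|d|)/|k|$. We have $k_1^2/k_2=1/\nu+O(\delta)$, and \eqref{defib} gives, modulo $O(\delta)$,
\begin{gather*}
p_1\equiv k_2+b_1k_1+\frac{b_2}\nu+\frac{b_3}{\nu^2k_1},\qquad
p_0\equiv b_0+\frac{b_4}{\nu k_1},\\
\partial_{\xi_1}p_1\equiv b_1+\frac{2b_2}{\nu k_1},\qquad
\partial_{\xi_2}p_1\equiv1 .
\end{gather*}
Thus \eqref{action} equals
$$
dc+k_1T_1c+(T_0+\kappa)c+k_1^{-1}T_{-1}c+O(\delta).
$$
By \eqref{transport}, the coefficients of $k_1$, $1$ and $k_1^{-1}$ in the three middle terms cancel. What is left is $dc+O(\delta)$, which proves \eqref{quasi}.
\end{proof}

The parameter $N$ is there to make the conjugation invertible. Set
$$
A=\Op(c),\qquad B=\Op(1/c^\flat).
$$

\begin{lemm}\label{lemm:AB}
There is $r$ such that, on each $r$-bounded set and for $N$ large enough, $A$ and $B$ are invertible on $H^t$ for $|t|\le2$, with uniformly bounded inverses. Moreover $(AB-1)^*$ is of order $-1/4$.
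\end{lemm}

\begin{proof}
Uniformly in $N$, the symbols $(c^\flat)^{\pm1}$ are $O(1)$, their first derivatives in $\xi$ are $O((N+|\xi|)^{-1})$, and $c-c^\flat=O((N+|k|)^{-1/4})$. The symbol of a product $\Op(a)\Op(a')$ is $\sum_l a(y,k+l)\widehat{a'}(l,k)e^{il\cdot y}$. It follows that the symbols of $AB-1$ and $BA-1$ are $O((N+|k|)^{-1/4})$, uniformly in $N$. These two operators thus have norm $O(N^{-1/4})$ on $H^t$, and the lemma follows.
\end{proof}

\subsection{The parametrix}

Let $\cD$ be the Fourier multiplier with symbol
$$
d_*(k)=|k_2|-\nu_0k_1^2-\kappa_* .
$$
In finite depth this symbol has at most finitely many zeros, by \eqref{dioph}, and we replace it by $1$ at these points. In deep water $|d_*(k)|\ge\dist(\tau,q^{-1}\xZ)>0$. Since $|d_*(k)|\le1$ implies $k_1^2\le C\jk$, we have in both cases
\begin{equation}\label{lower}
C^{-1}\jk^{-3/4}\le|d_*(k)|\le C\jk^2,
\end{equation}
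locally uniformly in $\tau$. This is the only place where \eqref{dioph} is used.

\begin{prop}\label{prop:E}
For each $N$ there are $2\times2$ matrices of operators $E$, $K$ and $\Xi$, of respective orders $3$, $-1/4$ and $4$, such that
\begin{equation}\label{EF}
EF'=1+K+\Xi
\end{equation}
and the following properties hold.
\begin{enumerate}[i)]
\item $\Xi(w)=0$ if $w$ is tuned.
\item There is $r$ such that, on each $r$-bounded set and for $N$ large enough,
\begin{equation}\label{inj}
\|f\|_{-2}\le C\|Ef\|_0\qquad\text{for all }f\in H^3 .
\end{equation}
\item The three operators preserve the symmetries defining $X^s$, and they are equivariant under translations in $x_2$. If $u=0$, they are Fourier multipliers independent of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
\noindent{\sc Step} 1: The scalar operator.
Define a symbol $\fe$ by
$$
\cL A\cD^{-1}=A+\Op(\fe).
$$
At any state, $\fe=O(\jk^3)$ by \eqref{action} and \eqref{lower}. Put
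$$
\vartheta(k)=\max\bigl\{0,\ 1-\jk^3\bigl(|\nu(w)-\nu_0|+|\kappa(w)-\kappa_*|\bigr)\bigr\}.
$$
Where $\vartheta\ne0$, we have $|d-d_*|\le C\jk^{-1}$, so \eqref{quasi} holds with $d_*$ in place of $d$. Dividing by $d_*$ and using \eqref{lower}, we find that $\vartheta\fe=O(\jk^{-1/4})$.

Let $Q=YB^*\cD^{-1}A^*Y^*$, which is of order $3/4$. Since $\cL$ is symmetric,
$$
QL=Y\bigl(\cL A\cD^{-1}B\bigr)^*Y^{-1}=1+K_0+\Xi_0,
$$
where
$$
K_0=Y\bigl(AB-1+\Op(\vartheta\fe)B\bigr)^*Y^{-1},\qquad
\Xi_0=Y\bigl(\Op((1-\vartheta)\fe)B\bigr)^*Y^{-1}.
$$
These operators are of orders $-1/4$ and $3$, and $\Xi_0$ vanishes at tuned states. For $N$ large, Lemma~\ref{lemm:AB} and \eqref{lower} give
\begin{equation}\label{injQ}
\|g\|_{-2}\le C\|Qg\|_0 .
\end{equation}

\smallbreak
\noindent{\sc Step} 2: The system.
Recovering $\dot\sigma$ from \eqref{lin1} costs one derivative, while $K_0$ gains only a quarter. We therefore introduce $T=\sum_{j=0}^4(-K_0)^j$, which satisfies $T(1+K_0)=1+K_0^5$. Given $f=(f_1,f_2)$, define $Ef=(\tilde\sigma,\tilde\psi)$ by
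\begin{gather*}
f_0=f_1+\fb f_2,\qquad g=f_2+\cnx(\fa^{-1}f_0V),\qquad v=Qg,\\
\tilde\sigma=\fa^{-1}\bigl(f_0-V\cdot\nabla Tv\bigr),\qquad \tilde\psi=v+\fb\tilde\sigma .
\end{gather*}
Then $E$ is of order $11/4$, hence of order $3$. Let $f=F'(\dot\sigma,\dot\psi)$ and $\dot v=\dot\psi-\fb\dot\sigma$. By \eqref{lin1} and \eqref{lin2}, $f_0=\fa\dot\sigma+V\cdot\nabla\dot v$ and $v=(1+K_0+\Xi_0)\dot v$. Therefore
\begin{align*}
\tilde\sigma-\dot\sigma&=-\fa^{-1}V\cdot\nabla\bigl(K_0^5+T\Xi_0\bigr)\dot v,\\
\tilde\psi-\dot\psi&=(K_0+\Xi_0)\dot v+\fb(\tilde\sigma-\dot\sigma).
\end{align*}
Collect in $\Xi$ the terms which contain $\Xi_0$, and in $K$ the others. This proves \eqref{EF} and i), with the stated orders.

The norm $\|Ef\|_0$ bounds $\|v\|_0$. By \eqref{injQ} it then bounds $\|g\|_{-2}$, and by the formula for $\tilde\sigma$ it bounds $\|f_0\|_{-1}$. These in turn bound $\|f_2\|_{-2}$ and $\|f_1\|_{-2}$, which proves ii).

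The symmetries in iii) are inherited from Lemmas~\ref{lemm:change} and~\ref{lemm:transport} and from the definition of $c$. If $u=0$, then $A=B=1$, and $Y,\fa,\fb,V$ are constants.
\end{proof}

\section{Paralinearization of the full system}\label{sec:para}

In this section we prove Theorem~\ref{theo:fixed}. The operator $E$ cannot be used as it stands, because its coefficients are less regular than $u$. We truncate it in the manner of Bony's paraproduct~\cite{Bony}.

Fix an integer $s_0\ge13$ so large that the following hold for $r=s_0$: the functions $\nu,\kappa$ are of class $C^1$; the families $E,K,\Xi,F'$ satisfy Definition~\ref{defi:order} with $\rho=5$; the identity \eqref{EF} holds on $H^5$; and Proposition~\ref{prop:E} ii) applies. Given an $s_0$-bounded set $\cB$, fix $N$ so that \eqref{inj} holds on $\cB$.

\subsection{Truncation of the parametrix}

Let $\Delta_i=S_{2^i}-S_{2^{i-1}}$ for $i\ge0$, so that $\sum\Delta_i=1$. Given an integer $n\ge1$ and an operator $\mathcal A$, set
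$$
\Pi_i=S_{2^{i-n}},\qquad \mathcal A^\pi=\sum_{i\ge0}\Delta_i\,\mathcal A\,(1-\Pi_i).
$$
Fourier multipliers are left unchanged by this operation. By \eqref{ord2}, for all large $n$ we have, on $\cB$,
\begin{equation}\label{offdiag}
\|\Delta_i\,\mathcal A\,\Pi_if\|_0\le C\,4^{-i}\|f\|_{-2}\qquad\text{for }\mathcal A\in\{E,K,\Xi\},
\end{equation}
with $C$ independent of $n$ and $i$. Since $\Pi_i=0$ for $i<n$, summation gives $\|(E-E^\pi)f\|_0\le C4^{-n}\|f\|_{-2}$. In view of \eqref{inj}, we can therefore fix $n$ so that
\begin{equation}\label{injpi}
E^\pi(w)\text{ is injective on }H^3\text{ for every }w\in\cB .
\end{equation}
We define
\begin{equation}\label{defiK}
\cK(w)=E^\pi(w)F(w)-\Xi^\pi(w)u-u .
\end{equation}
If $w$ is tuned, then $u+\cK(w)=E^\pi F(w)$. Part i) of Theorem~\ref{theo:fixed} thus follows from \eqref{injpi}.

\subsection{The gain of regularity}

\begin{prop}\label{prop:gain}
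Let $s\ge s_0$ and $M>0$. If $w\in\cB$ and $\|u\|_s\le M$, then
\begin{equation}\label{block}
\|\Delta_i\cK(w)\|_0\le C\,2^{-(s+1/4)i}\|u\|_s\qquad(i\ge0),
\end{equation}
where $C$ depends only on $\cB$, $s$ and $M$.
\end{prop}

\begin{proof}
We omit the parameters and write $F(u)$. As $\|F(u)\|_3\le C\|u\|_s$, only large values of $i$ need to be considered. Put
$$
R=2^{(1-1/s)i},\qquad v=(1-S_R)u .
$$
For $i$ large, $R\le2^{i-n}$, so that $\Delta_iu=\Delta_iv$ and $(1-\Pi_i)u=(1-\Pi_i)v$. Also, $h+\sigma$ is bounded below along the segment from $S_Ru$ to $u$. By Taylor's formula,
$$
F(u)=F(S_Ru)+F'(u)v+\mathfrak r,\qquad
\|\mathfrak r\|_3\le C\|v\|_5^2\le CR^{-2(s-5)}\|u\|_s .
$$
Inserting this in \eqref{defiK} and using \eqref{EF}, we get
\begin{equation}\label{decomp}
\begin{aligned}
\Delta_i\cK(w)={}&\Delta_iK(1-\Pi_i)u
+\bigl[\Delta_i(K+\Xi)\Pi_iv-\Delta_iE\,\Pi_iF'v\bigr]\\
&+\Delta_iE(1-\Pi_i)\mathfrak r+\Delta_iE(1-\Pi_i)F(S_Ru).
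\end{aligned}
\end{equation}
We estimate the four terms in $L^2$.

Since $K$ maps $L^2$ to $H^{1/4}$, the first term is bounded by
$$
C2^{-i/4}\|(1-\Pi_i)u\|_0\le C2^{-(s+1/4)i}\|u\|_s .
$$
By \eqref{offdiag}, the bracket is bounded by
$$
C4^{-i}\|v\|_0\le C4^{-i}R^{-s}\|u\|_s=C2^{-(s+1)i}\|u\|_s .
$$
The third term is bounded by $C\|\mathfrak r\|_3\le C2^{-(s+1)i}\|u\|_s$, because $2(s-5)(1-1/s)\ge s+1$ for $s\ge13$.

For the last term we use that, for every integer $t\ge0$,
\begin{equation}\label{scaling}
\|F(S_Ru)\|_t\le C_tR^{t+2}\|u\|_s .
\end{equation}
To see this, note that $|\partial^\alpha S_Ru|\le C_\alpha R^{|\alpha|-1}\|u\|_s$ for $|\alpha|\ge1$. Dilate the fluid domain of $S_R\sigma$ by the factor $R$. Its upper boundary becomes a graph whose derivatives of all positive orders are bounded independently of $R$, and all derivatives of the Dirichlet datum are bounded by $C_\alpha\|u\|_s$. The harmonic extension is bounded by $C\|u\|_s$, by the maximum principle. Local Schauder estimates bound all its derivatives at the surface in the same way. Undoing the dilation gives $|\partial^\alpha G(S_R\sigma)S_R\psi|\le C_\alpha R^{|\alpha|+1}\|u\|_s$, and \eqref{scaling} follows.

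The last term in \eqref{decomp} is thus bounded, for $t\ge3$, by
$$
C_t2^{-(t-3)i}R^{t+2}\|u\|_s=C_t2^{(5-(t+2)/s)i}\|u\|_s .
$$
Taking $t\ge s(s+6)$ completes the proof.
\end{proof}

Summing \eqref{block} gives \eqref{gain}. Each map $w\mapsto\Delta_i\cK(w)$ is continuous by Lemma~\ref{lemm:calculus} i), and their series converges in $X^{s_0}$ uniformly on $\cB$. Hence $\cK$ is continuous, and Theorem~\ref{theo:fixed} is proved.

\section{A priori bounds for the parameters}\label{sec:param}

We now show that fixing the invariants prevents $\mu$ and $\ell$ from degenerating. For flat waves this is clear from \eqref{flatinv}. The same orders of magnitude turn out to persist at finite amplitude.

\begin{prop}\label{prop:param}
Let $m\ge6$ and $M\ge1$. There is $C$, depending only on $m$, $M$ and $\nu_0$, such that every diamond wave with
$$
|\sigma|_m\le M,\quad V_1\ge\frac1M,\quad h+\sigma\ge\frac1M,\quad
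\nu=\nu_0,\quad -M\le\kappa\le-\frac1M
$$
satisfies $|\psi|_{m-1}\le C$, $C^{-1}\le\mu,\ell\le C$ and $\fa\ge C^{-1}$.
\end{prop}

\begin{proof}
All constants below depend only on $m,M,\nu_0$. We write $a\sim b$ when $a/b$ lies between two positive constants.

\smallbreak
\noindent{\sc Step} 1: The velocity.
The potential $\Phi$ has zero normal derivative on the surface and on the bottom. It equals $0$ on $x_1=0$ and $\pi$ on $x_1=\pi$. In deep water $\phi\to0$ as $z\to-\infty$, since $\phi$ is odd in $x_1$. By the maximum principle and Hopf's lemma, $0\le\Phi\le\pi$ for $0\le x_1\le\pi$. Hence $|\phi|\le\pi$. Local Schauder estimates for the Neumann problem, in the physical variables, then give
$$
|\psi|_{m-1}+|V|_{m-2}+|\fb|_{m-2}+|\fa-\mu|_{m-3}\le C .
$$
Moreover $\fa\ge c\mu$ by Lemma~\ref{lemm:taylor}.

\smallbreak
\noindent{\sc Step} 2: $\mu\sim\ell$.
In the physical variables, the streamlines are labelled by $\ell t$. They solve a differential equation with bounded coefficients, and are $2\pi$-periodic in $x_1$. So $|\nabla(\ell t)|\sim1$ and $|\nabla(\ell t)|_2\le C$. Consequently $\ell\lambda[t]\sim1$ and $|\ell\lambda[t]|_2\le C$.

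Along a streamline $d\fb/dx_1=(\fa-\mu)/V_1$. By periodicity, $\int_0^{2\pi}\fa\,dx_1\sim\mu$ along each of them. The Cauchy--Schwarz inequality and the bound $\fa\ge c\mu$ now give $\Gamma^2\sim\mu/\ell$ in \eqref{Theta}. Since $\nu=\nu_0$, we deduce from \eqref{definu} and \eqref{p1} that
$$
\mu\sim\ell,\qquad \Gamma\sim1,\qquad \omega'\sim1,\qquad \gamma\sim\ell^{-1},\qquad
g_{11}\sim\ell^2|\nabla y_1|^2 .
$$
As $g_{11}\le2g_{11}-g_{12}^2\le2g_{11}$, formula \eqref{kappa} yields
\begin{align}
\kappa&\le C\sup|\partial_{y_1}\log\varrho|^2+C\ell-c\,\ell^2\inf|\nabla y_1|^2,\label{kup}\\
\kappa&\ge-C\ell-C\ell^2\sup|\nabla y_1|^2 .\label{klow}
\end{align}

\smallbreak
\noindent{\sc Step} 3: Upper bound for $\ell$.
Suppose that $\ell\ge1$, so that $\fa\ge c$. By \eqref{eikonal}, $V\cdot\nabla=\sqrt{\nu\fa\gamma}\,\partial_{y_1}$, and $\fa\gamma\ge c$. In particular $|\nabla y_1|\ge c$. Computing the divergence in the variables $y$ gives $\cnx V=V\cdot\nabla\log(J\sqrt{\fa\gamma})$. Since $\gamma=\omega'(t)\lambda[t]$ and $V\cdot\nabla t=0$, it follows that
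$$
V\cdot\nabla\log\varrho=\cnx V+\frac12V\cdot\nabla\log\frac{\ell\lambda[t]}{\fa} .
$$
The right-hand side is bounded, and hence so is $\partial_{y_1}\log\varrho$. Then \eqref{kup} gives $-M\le C+C\ell-c\ell^2$, so $\ell\le C$.

\smallbreak
\noindent{\sc Step} 4: Lower bound for $\ell$.
Suppose that $\ell\le1$, so that $c\ell\le\fa\le C$. We use the coordinates $(x_1,t)$. In the physical variables, $\ell^{-1}\partial_t$ is a vector field bounded in $C^1$. Hence $|\partial_t^2\fa|\le C\ell^2$, and $|\partial_t\fa|\le C\ell^2$ by periodicity in $t$. It follows that the logarithmic derivatives in $t$ of $\fa$, $\lambda[t]$ and $V_1$ are all bounded by $C\ell$. Therefore $|\partial_t\Theta|\le C\ell\,\Theta$, and \eqref{definu} gives
$$
|\partial_ty_1|\le C\ell,\qquad |\partial_{x_1}y_1|=\Theta/\Gamma\le C\ell^{-1/2}.
$$
As $|\nabla t|\le C/\ell$, we get $|\nabla y_1|^2\le C/\ell$. Then \eqref{klow} gives $-1/M\ge-C\ell$, so $\ell\ge c$.
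\end{proof}

\section{Global bifurcation}\label{sec:degree}

Rabinowitz's alternative would allow $\cC$ to return to a flat wave, and it needs an odd crossing number. We use instead the circle of translations in $x_2$ and the variational structure of \eqref{syst}. As in the proof of the global Lyapunov center theorem~\cite{AY}, we add a parameter which is forced to vanish at solutions.

\subsection{The global Hopf theorem}

We recall the result that we need from equivariant degree theory; see \cite{EGKW,GM,IV}. Let $\xX$ be a real Hilbert space with a strongly continuous action of $S^1$ by linear isometries. Then $\xX=\bigoplus_{j\ge0}\xX_j$, where $\xX_0$ is the space of fixed vectors and, for $j\ge1$, $\xX_j$ is a complex space on which $e^{i\theta}$ acts as multiplication by $e^{ij\theta}$.

Let $\cO\subset\xX\times\xR^2$ be open and invariant. Let $\cF\colon\cO\to\xX$ be continuous and equivariant, and such that $\cF(U,\alpha)-U$ has relatively compact range. Assume that, at the points $(0,\alpha)$ of $\cO$:
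\begin{enumerate}[i)]
\item $\cF(U,\alpha)=D(\alpha)U+o(\|U\|)$ locally uniformly in $\alpha$, where $D(\alpha)-1$ is a compact linear operator, norm continuous in $\alpha$;
\item $D(\alpha)$ is invertible on $\xX_0$;
\item the \emph{singular} values of $\alpha$, at which $D(\alpha)$ is not invertible, are isolated.
\end{enumerate}
For a singular $\alpha$, let $\epsilon(\alpha)=\pm1$ be the Leray--Schauder index of $D(\alpha)$ on $\xX_0$. Let $n_j(\alpha)$ be the winding number, along a small circle around $\alpha$, of the complex determinant of a finite dimensional reduction of $D$ on $\xX_j$.

\begin{theo}[from \cite{EGKW,GM,IV}]\label{theo:hopf}
Let $\mathcal Z\subset\cO$ consist of the zeros of $\cF$ with $U\ne0$ and of the points $(0,\alpha)$ with $\alpha$ singular. If $\cC$ is a compact connected component of $\mathcal Z$, then
$$
\sum_{(0,\alpha)\in\cC}\epsilon(\alpha)\,n_j(\alpha)=0\qquad\text{for every }j\ge1 .
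$$
\end{theo}

This is usually stated with $\cO$ the whole space. Its proof applies the $S^1$-degree in a small neighborhood of $\cC$, and involves $\cF$ only there.

\subsection{The flat waves}\label{sec:flat}

By \eqref{flatinv}, for each $\tau\in I$ there is exactly one tuned state $w_\tau=(0,\mu_\tau,\ell_\tau,\tau)$ with $u=0$. It is given by $\mu_\tau^2=-2\kappa_*/\nu_0$ and $\ell_\tau=\nu_0\mu_\tau$. Let $g_k(\tau)$ be the symbol of $G(0)$ at $w_\tau$. For $k_1\ge1$ and $k_1+k_2$ even, the mode $k$ contributes to the kernel of $F'(w_\tau)$ if and only if
\begin{equation}\label{kernel}
\mu_\tau g_k(\tau)=k_1^2 .
\end{equation}
The modes with $k_1=0$ never contribute, since $\psi$ is odd in $x_1$. We need two facts about \eqref{kernel}.

\smallbreak
\noindent\emph{All crossings have the same direction.} In finite depth, $\mu_\tau$ and $\ell_\tau$ are constant and $\partial_\tau(\mu_\tau g_k)>0$. In deep water, $\mu_\tau g_k=(\mu_\tau^2k_1^2+k_2^2/\nu_0^2)^{1/2}$, so that $\partial_\tau(\mu_\tau g_k)<0$.

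\smallbreak
\noindent\emph{Equation \eqref{kernel} has no solution with $k_2=0$ at $w_0$. If $\mu_0\le2$ or $h_0=\infty$, it has none at any $w_\tau$.} Indeed, such a solution has $k_1$ even and $\mu_\tau\tanh(hk_1)=k_1$. At $w_0$, the definition of $\mu_0$ gives $\mu_0\tanh h_0<1$, and $\tanh(h_0k_1)\le k_1\tanh h_0$. In finite depth with $\mu_0\le2$, we have $\mu_\tau\tanh(hk_1)<2\le k_1$. In deep water, $\mu_\tau=k_1$ would give $\tau=-\nu_0k_1^2/2\in q^{-1}\xZ$, which is excluded.

\subsection{Proof of Theorems \ref{theo:main} and \ref{theo:deep}}

Let $m=s_0+1$ and let $\cC$ be the component of $w_0$ in $\cS\cup\{w_0\}$. Suppose that none of the alternatives holds, where (d$'$) is used if $\mu_0\le2$ or $h_0=\infty$, and (d) otherwise. We shall reach a contradiction. This also shows that $w_0\in\cS$, since otherwise $\cC=\{w_0\}$.

\smallbreak
\noindent{\sc Step} 1: $\cC$ is compact.
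By Lemma~\ref{lemm:taylor}, $h\ge\min(h+\sigma)$. Since (c), respectively (c$'$), fails, $\tau$ stays in a compact subset of $I$, and $\kappa$ in a compact subset of $(-\infty,0)$. Since (a) and (b) also fail, Proposition~\ref{prop:param} shows that $\cC$ is $s_0$-bounded. It is closed in $\cW$, hence compact by Corollary~\ref{coro:compact}. It is invariant under translations in $x_2$, because these fix $w_0$.

\smallbreak
\noindent{\sc Step} 2: The map $\cF$.
Let $\cB$ be an open, invariant, $s_0$-bounded neighborhood of $\cC$ in $\cU^{s_0}$. Let $E^\pi$ and $\cK$ be as in Section~\ref{sec:para}. Put
$$
\xX=X^{s_0}\times\xR^2,\qquad U=(u,\mu-\mu_\tau,\ell-\ell_\tau),\qquad \alpha=(\tau,\beta),
$$
and let $S^1$ act by translations in $x_2$. Let $\Sigma$ be the Fourier multiplier with symbol $e^{-|k|^2}$. On $\cO=\{w\in\cB,\ |\beta|<1\}$ we define
$$
\cF(U,\alpha)=\bigl(u+\cK(w)+\beta E^\pi\Sigma\partial_2u,\ \nu(w)-\nu_0,\ \kappa(w)-\kappa_*\bigr).
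$$
Since $\Sigma$ is smoothing, $E^\pi\Sigma\partial_2u$ also satisfies \eqref{block}. So $\cF$ is continuous and equivariant, and $\cF-U$ has relatively compact range.

If $\cF=0$, then $w$ is tuned, and \eqref{injpi} gives
$$
F(w)+\beta\Sigma\partial_2u=0 .
$$
Now $F$ is the $L^2$ gradient of the translation invariant functional
$$
\frac12\int_{\xT^2}\bigl(\psi\,G(\sigma)\psi+\mu\sigma^2+2\sigma\partial_1\psi\bigr)\,dx ,
$$
so $F(w)$ is orthogonal to $\partial_2u$. As $\Sigma$ is positive, we get $\beta\partial_2u=0$, and then $F(w)=0$. By Corollary~\ref{coro:compact}, the zeros of $\cF$ are thus the three-dimensional waves of $\cW\cap\cB$ with $\beta=0$, and the two-dimensional ones with any $\beta$. The flat ones are those with $U=0$.

\smallbreak
\noindent{\sc Step} 3: The derivative at $U=0$.
As $U\to0$, we have $F(w)=F'(w_\tau)u+o(\|U\|)$ in $H^4$. The operators $E$ and $\Xi$ are continuous in the sense of Lemma~\ref{lemm:calculus} i). Moreover $E(w_\tau)$ is a Fourier multiplier and $\Xi(w_\tau)=0$. Consider the difference between the first component of $\cF$ and
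\begin{equation}\label{D}
E(w_\tau)\bigl(F'(w_\tau)+\beta\Sigma\partial_2\bigr)u=\bigl(1+K(w_\tau)+\beta E(w_\tau)\Sigma\partial_2\bigr)u .
\end{equation}
By the above, each of its dyadic blocks is $o(\|U\|)$. By \eqref{block}, the block of index $i$ is also at most $C2^{-i/4}\|U\|$ in $X^{s_0}$. The whole difference is therefore $o(\|U\|)$, locally uniformly in $\alpha$.

Since $\nu$ and $\kappa$ are of class $C^1$, assumption i) of Theorem~\ref{theo:hopf} holds. The operator $D(\alpha)$ is block triangular. Its diagonal blocks are \eqref{D} and the Jacobian matrix of \eqref{flatinv} with respect to $(\mu,\ell)$, whose determinant is $\ell/\mu>0$. These formulas define $D(\alpha)$, continuously, for all $\tau\in I$.

\smallbreak
\noindent{\sc Step} 4: Removal of the two-dimensional waves.
The symbol of $E(w_\tau)$ is invertible at each frequency, by \eqref{inj}. So $D(\alpha)$ is invertible on $\xX_0$ unless \eqref{kernel} has a solution with $k_2=0$. By our assumption, all two-dimensional waves in $\cC$ are flat. By \S\ref{sec:flat}, either $w_0$ is the only one, or $D$ is invertible on $\xX_0$ along the whole interval $I$. In both cases $D$ is invertible on $\xX_0$ at every flat wave of $\cC$, with the same index $\epsilon$.

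It follows that non-flat two-dimensional waves of $\cW$ cannot accumulate on $\cC$. Indeed, a limit would be a flat wave of $\cC$, and near such a wave $\cF$ has no zero with $0\ne U\in\xX_0$. After shrinking $\cO$ around $\cC\times\{\beta=0\}$, we may thus assume that ii) holds and that all zeros with $U\ne0$ are three-dimensional.

\smallbreak
\noindent{\sc Step} 5: The winding numbers.
Let $j\ge1$. The space $\xX_j$ is the sum, over $k=(k_1,j)$ with $k_1\ge0$ and $k_1+j$ even, of the spaces of pairs
$$
\sigma=\RE\bigl(\hat\sigma e^{ijx_2}\bigr)\cos k_1x_1,\qquad
\psi=\RE\bigl(\hat\psi e^{ijx_2}\bigr)\sin k_1x_1 .
$$
On each of them $E(w_\tau)$ is an invertible matrix, continuous in $\tau$, and does not contribute to winding numbers. Put $s_k=je^{-|k|^2}>0$. If $k_1=0$, the other factor in \eqref{D} is the nonzero scalar $\mu_\tau+i\beta s_k$. If $k_1\ge1$, it is the matrix
$$
\begin{pmatrix}\mu_\tau+i\beta s_k&k_1\\ k_1&g_k+i\beta s_k\end{pmatrix},
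$$
whose determinant is
$$
\mu_\tau g_k-k_1^2-\beta^2s_k^2+i\beta s_k(\mu_\tau+g_k).
$$
This vanishes exactly when $\beta=0$ and \eqref{kernel} holds, which happens for at most one $\tau$. Since $D-1$ is compact and norm continuous, only finitely many $k$ can be involved while $\alpha$ stays in a compact set. So iii) holds. At a zero, the winding number of the determinant is the sign of $\partial_\tau(\mu_\tau g_k)$. By \S\ref{sec:flat}, this sign is the same for all $k$ and $\tau$. Hence all nonzero numbers $n_1(\alpha)$ have the same sign. At $w_0$ we have $n_1\ne0$, because $k=(1,1)$ solves \eqref{kernel} there.

\smallbreak
\noindent{\sc Step} 6: Conclusion.
By Steps 2 and 4, the set $\mathcal Z$ coincides with $(\cS\times\{0\})\cap\cO$, up to isolated points. So $\cC\times\{0\}$ is a compact component of $\mathcal Z$. By Steps 4 and 5, the sum in Theorem~\ref{theo:hopf} does not vanish for $j=1$. This contradiction completes the proof. \qed

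\begin{rema}
By Step 3, a zero of $\cF$ near $w_0$ is at distance $o(\|U\|)$ from the kernel of $D$ at $w_0$. If $(1,\pm1)$ are the only solutions of \eqref{kernel} at $w_0$, the waves of $\cC$ close to $w_0$ therefore have the expected short-crested form $\sigma=\eps\cos x_1\cos x_2+o(\eps)$, up to a translation in $x_2$.
\end{rema}

\end{document}
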